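# The favorite region of a directed polymer at low temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the favorite region conjecture for directed polymers in an i.i.d. environment, in every dimension and throughout the low temperature phase. For any symmetric reference walk of finite range, the position of the polymer at any time is tight around its quenched mode, uniformly in that time and in the length of the polymer. We also show that the polymer measure is mixing along the path, that one favorite path suffices for overlap localization, and that the fluctuations of the log-partition function diverge. Finally, the single-copy condition of Bates and Chatterjee holds for symmetric walks with all moments finite, and fails for symmetric walks with power-law tails.

## 1. Introduction

A directed polymer is a random walk reweighted by a random space-time potential. At low temperature the walk is drawn to a few exceptional sites, and a basic question is how these sites are arranged. On a tree they form many well-separated clusters. The *favorite region conjecture* predicts that on a lattice there is only one cluster, of bounded diameter. The dissertation of Bates [3] proves this along a set of lengths of positive density, and leaves open whether the tree picture might take over in high dimensions. We show that it does not. In brief:

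- There is one favorite region, at every length and at every time along the path.
- Positions of the polymer at distant times are nearly independent, given the environment.
- The log-partition function is not tight under any centering.
- The single-copy condition of [3, 6] depends on the tail of the reference walk, and we locate the threshold.

### 1.1. The model of directed polymers in random environment

Fix $d\ge1$, and write $|x|$ for the $\ell^1$ norm on $\mathbb R^d$. Let $\sigma$ be a random walk on $\mathbb Z^d$ started at $0$, with step distribution $P$. Throughout, we assume

$$P(0)<1,\qquad P(x)=P(-x)\quad\text{for all }x. \tag{1.1}$$

Let $(\omega(t,x):t\ge1,\,x\in\mathbb Z^d)$ be i.i.d. non-constant random variables under $\mathbb P$. Put $\lambda(\beta)=\log\mathbb E e^{\beta\omega}$, and fix $\beta>0$ with

$$\lambda(\pm\beta)<\infty. \tag{1.2}$$

The *polymer measure* of length $n$ is

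$$\mu_n(\sigma)=\frac1{Z_n}\prod_{t=1}^nP(\sigma_t-\sigma_{t-1})\,e^{\beta\omega(t,\sigma_t)},$$

where $Z_n$ normalizes. The sequence $\mathbb E\log Z_n$ is superadditive, and the *free energy*

$$p(\beta)=\lim_n \tfrac1n\mathbb E\log Z_n=\sup_n \tfrac1n\mathbb E\log Z_n$$

is finite and at most $\lambda(\beta)$ [3, Section 2.3]. The *low temperature phase* is defined by

$$p(\beta)<\lambda(\beta). \tag{1.3}$$

### 1.2. An overview of known results

For simple random walk, (1.3) holds at every $\beta>0$ when $d\le2$ [11, 16]. Junk and Lacoin [13] proved that it is equivalent to strong disorder in every dimension; see [17] for weaker moment assumptions. Macroscopic atoms of the endpoint distribution were found in [7, 10]. Their geometry was studied by Bates and Chatterjee [6] and by Bates [4], with the following outcome.

**Theorem A** ([3, Theorems 2.2.2 and 2.10.7]). *Suppose $\lambda(\pm\beta')<\infty$ for some $\beta'>\beta$. Let $G_i(\delta,K)$ be the event that $\mu_i(\sigma_i\in\cdot)$ gives mass greater than $1-\delta$ to a set of diameter at most $K$. If (1.3) holds, then for each $\delta\in(0,1)$ there are $K$ and $\theta>0$ such that*

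$$\liminf_{n\to\infty}\frac1n\sum_{i<n}\mathbf 1_{G_i(\delta,K)}\ge\theta\quad\text{a.s.}$$

*If (1.3) fails, these averages tend to $0$ for every $\delta\in(0,1)$ and every $K$.*

One may take $\theta=1-\delta$ under the *single-copy condition*, which we recall in Section 7.2. Verifying this condition is the first open problem in [3, Section 2.11]. To our knowledge, a single favorite region has been established only in integrable models with $d=1$: by Comets and Nguyen [9] for the stationary log-gamma polymer, and by Das and Zhu [12] for the continuum polymer. Both papers also identify a limit law.

Localization of the whole path is measured by the *overlap*

$$\mathcal R(\sigma,\sigma')=\frac1n\sum_{t=1}^n\mathbf 1\{\sigma_t=\sigma'_t\}.$$

Positive overlap was proved for special environments in [8], [3, Chapter 3] and [5]. The strongest result we know is due to Li, Sun, Wei and Zhang [17]. For simple random walk, they show that throughout strong disorder most of the mass of $\mu_n$ has positive overlap with one of *finitely many* paths. Their result also covers environments that violate (1.2).

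For $d=1$, the fluctuations of $\log Z_n$ are of order at least $\sqrt{\log n}$ for nearly all environments [3, Theorem 5.3.9]. For $d\ge2$ and fixed $\beta$, we know of no earlier proof that they diverge.

### 1.3. An overview of results proved in this paper

We assume (1.1)–(1.3) from now on. Let $x_{n,t}$ be the lexicographically first mode of $\mu_n(\sigma_t=\cdot)$. Our main result is the following.

**Theorem 1.1.** *If $P$ has finite range, then*

$$\lim_{K\to\infty}\ \sup_{0\le t\le n<\infty}\mathbb E\,\mu_n\big(|\sigma_t-x_{n,t}|>K\big)=0.$$

The case $t=n$ is the favorite region conjecture, with no averaging over lengths. By Theorem A, hypothesis (1.3) cannot be dropped. We deduce Theorem 1.1 from a mixing property. Define

$$D(s,t)=\sum_{x,y}\big|\mu_n(\sigma_s=x,\sigma_t=y)-\mu_n(\sigma_s=x)\,\mu_n(\sigma_t=y)\big|.$$

**Theorem 1.2.** *If $P$ has finite range, then the following statements hold.*

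(a) $\mathbb E D(s,t)\to0$ *as $t-s\to\infty$, uniformly over $0\le s\le t\le n<\infty$.*

(b) *The variance of $\mathcal R$ under $\mu_n^{\otimes2}$ tends to $0$ in $L^1(\mathbb P)$, and*

$$\lim_{\delta\downarrow0}\limsup_{n\to\infty}\mathbb E\,\mu_n^{\otimes2}(\mathcal R\le\delta)=0.$$

By (b) and Markov's inequality, for every $\varepsilon>0$ there is $\delta>0$ with the following property. For large $n$, with probability at least $1-\varepsilon$, a *single* path $\sigma'$ in the support of $\mu_n$ satisfies $\mu_n(\mathcal R(\cdot,\sigma')>\delta)\ge1-\varepsilon$. Thus one may take $k=1$ in [3, Theorem 3.1.7] for these walks, with no Gaussian or differentiability hypothesis.

**Theorem 1.3.** *If $P$ has finite range, then for every $L<\infty$,*

$$\lim_{n\to\infty}\ \sup_{a\in\mathbb R}\mathbb P\big(|\log Z_n-a|\le L\big)=0.$$

Theorem A allows an arbitrary reference walk. The single-copy condition does not.

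**Theorem 1.4.** *Suppose $\lambda(\pm\beta')<\infty$ for some $\beta'>\beta$.*

(a) *If $\sum_x|x|^qP(x)<\infty$ for every $q>0$, the single-copy condition holds. In particular, one may take $\theta=1-\delta$ in Theorem A.*

(b) *If $\sum_xP(x)^\alpha=\infty$ for some $\alpha>0$, the single-copy condition fails.*

When $P(x)$ is a non-increasing function of $|x|$, exactly one of the two cases occurs, because then $P(x)^\alpha\,\#\{y:|y|\le|x|\}\le\sum_yP(y)^\alpha$.

### 1.4. Proof sketch

Normalize so that $p(\beta)=0$. The proof has four steps.

First, in Section 3 we show that $\mathbb EZ_n^\theta$ grows exponentially for *every* $\theta>0$. This is false on a tree at low temperature. It means that a block of the environment can multiply the weight of the paths crossing it by a large factor $U$ with probability $U^{-\varepsilon}$, where $\varepsilon$ is as small as we like. The argument combines pattern insertion, as in Kesten [15], with the use of rare blocks by Junk and Lacoin [13].

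Second, in Section 4 we bound the increments of $\mathbb E\log Z_n$ uniformly in $n$. This is what removes Cesàro averaging from the results.

Third, in Section 5 we insert a fresh slab of environment into the polymer. If the polymer had many candidate positions of non-negligible weight, one of them would meet a favorable block, and the free energy would increase more than Section 4 permits. So the ordered atoms of every marginal decay faster than any power.

Fourth, in Section 6 we use the Markov property to make $k$ layers of the environment act almost independently on the position at an earlier time. That position has only $e^{o(k)}$ relevant values, so some layer has almost no influence on it. This forces mixing.

## 2. General preliminaries

Subtracting a constant from $\omega$, we assume $p(\beta)=0$. Write

$$\xi(t,x)=e^{\beta\omega(t,x)},\qquad a_n=\mathbb E\log Z_n,\qquad M=\max\{2,\mathbb E\xi,\mathbb E\xi^{-1}\}.$$

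Then $a_n\le0$, $a_n=o(n)$ and $\mathbb E\xi>1$. We call $\xi(t,\cdot)$ the *layer* at time $t$. Constants $c,C>0$ may change from line to line, and $\|\cdot\|$ denotes the $\ell^1$ norm of a signed measure.

Let $Z_{s,t}(x,y)$ be the total weight of paths from $(s,x)$ to $(t,y)$; it uses the layers in $(s,t]$. Put $Z_n(y)=Z_{0,n}(0,y)$. A superscript $[r]$ restricts to paths whose steps all have length at most $r$.

We also run the walk on $V=\mathbb N\times\mathbb Z^d$. It stays in its initial copy of $\mathbb Z^d$, and the environment is i.i.d. over all copies. A *system* is a pair $(f,n)$, where $f$ is a probability mass function on $V$, possibly random but independent of the environment. Its partition function $Z_n^f$ and polymer measure $\mu_n^f$ are defined by giving $\sigma_0$ the reference law $f$. Under $\mu_n^f$, the path is a time-inhomogeneous Markov chain.

**Lemma 2.1.** *Let $\nu$ be a deterministic probability measure on paths, and let $F=\prod_{j=1}^k\xi(t_j,\sigma_{t_j})$ for distinct times $t_j$. Put $S=\log\nu(F)-\mathbb E\log\nu(F)$.*

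(a) *We have $1/\nu(F)\le\nu(1/F)$ and $\mathbb E\,\nu(F^{\pm1})\le M^k$.*

(b) *For $|\gamma|\le1/2$, we have $\mathbb Ee^{\gamma S}\le e^{C\gamma^2k}$, where $C$ depends only on $M$. Hence $\mathbb ES^2\le Ck$, and any $N$ variables of this form satisfy*

$$\mathbb E\max_{i\le N}S_i\le\gamma^{-1}\log N+C\gamma k,\qquad 0<\gamma\le1/2. \tag{2.1}$$

*Proof.* Part (a) follows from the Jensen and Tonelli theorems. For (b) we follow Liu and Watbled [18]. Reveal the layers one at a time, with filtration $(\mathcal F_j)$. The $j$th martingale difference of $S$ is

$$d_j=\mathbb E[\log X\mid\mathcal F_j]-\mathbb E[\log X\mid\mathcal F_{j-1}],$$

where $X=\sum_xc(x)\xi(t_j,x)$ and the probability vector $c$ depends only on the other layers. By (a) and Jensen's inequality, $\mathbb E[e^{|d_j|}\mid\mathcal F_{j-1}]\le2M^2$. Now use $e^{\gamma u}\le1+\gamma u+C\gamma^2e^{|u|}$. Finally, (2.1) follows from $e^{\gamma\max S_i}\le\sum_ie^{\gamma S_i}$. $\square$

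Part (b) applies to any nonzero finite measure $\nu$, and so to restricted partition functions. Part (a) gives

$$|a_{n+1}-a_n|\le\log M. \tag{2.2}$$

We will also use the following consequence of $Y\le\sqrt Y$ and the Cauchy–Schwarz inequality: for $Y_1,Y_2\ge0$,

$$0\le Y\le\min\{1,Y_1Y_2\}\quad\Longrightarrow\quad\mathbb EY\le(\mathbb EY_1\,\mathbb EY_2)^{1/2}. \tag{2.3}$$

**Lemma 2.2.** *As $m\to\infty$, $\mathbb E(\log Z_{2m}(0))^-=o(m)$.*

*Proof.* Fix $\delta>0$. By monotone convergence there are $\ell$ and $r$ with $\mathbb E\log Z_\ell^{[r]}>-\delta\ell$. Superadditivity then gives $\mathbb E\log Z_m^{[r]}\ge-\delta m-O(1)$. There are at most $(2rm+1)^d$ possible endpoints, so by (2.1) some $w$ satisfies $\mathbb E\log Z_m(w)\ge-\delta m-o(m)$.

We have $Z_{2m}(0)\ge Z_m(w)Z_{m,2m}(w,0)$, and by (1.1) the two factors have the same law. Thus $\mathbb E\log Z_{2m}(0)\ge-2\delta m-o(m)$. The variance bound in Lemma 2.1 completes the proof. $\square$

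## 3. Fractional moments

Consider the property

$$\text{for every }\theta\in(0,1)\text{ there is }n\text{ such that }\mathbb EZ_n^\theta>1. \tag{F}$$

**Theorem 3.1.** *If $P$ has all moments finite, then* (F) *holds.*

We need two lemmas. The first holds for every $P$.

**Lemma 3.2.** *Let $0<\gamma<\min\{1,\alpha\}$, and suppose $\mathbb EZ_n^\gamma>1$ for some $n$. Then there are integers $r,s_0\ge1$, a site $w$, and $u>1$ such that*

$$\mathbb P\big(Z^{[r]}_{js_0}(jw)\ge u^j\big)\ge u^{-j\alpha}\quad\text{for all }j\ge1.$$

*One may also require that $w=0$ and that $s_0$ is even.*

*Proof.* Choose $r$ with $\mathbb E(Z_n^{[r]})^\gamma>1$. By concavity of $t\mapsto t^\gamma$, the sequence $s\mapsto\mathbb E(Z_s^{[r]})^\gamma$ is supermultiplicative. It therefore grows exponentially along multiples of $n$.

Suppose $\mathbb P(Z_s^{[r]}(w)\ge u)<u^{-\alpha}$ for all $s$, $w$ and $u>1$. Then $\mathbb EZ_s^{[r]}(w)^\gamma\le C$, so $\mathbb E(Z_s^{[r]})^\gamma\le C(2rs+1)^d$, a contradiction. This proves the case $j=1$, and concatenating $j$ independent blocks gives the rest. For the last assertion, concatenate a block of displacement $w$ with one of displacement $-w$, and replace $(s_0,u)$ by $(2s_0,u^2)$. $\square$

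Put $b_n=(2n^2+1)^d$.

**Lemma 3.3.** *Suppose $P$ has all moments finite, $\gamma\in(0,1)$, and $\mathbb EZ_n^\gamma\le1$ for every $n$. Then $\mathbb E(Z_n^{[n]})^\gamma\ge1/(2b_n)$ for large $n$.*

*Proof.* Let $A_n=\sum_x\mathbb EZ_n(x)^\gamma$. As in [11], subadditivity of $t\mapsto t^\gamma$ gives $A_n^j\ge\mathbb EZ_{jn}^\gamma\ge e^{\gamma a_{jn}}$. Letting $j\to\infty$ shows that $A_n\ge1$.

For $m\le n$ we have $\sum_x\mathbb EZ_m^{[n]}(x)^\gamma\le b_n$. Decompose paths according to their steps of length greater than $n$, and use subadditivity again:

$$1\le A_n\le\sum_x\mathbb EZ_n^{[n]}(x)^\gamma+b_n\sum_{i\ge1}\Big(nMb_n\sum_{|z|>n}P(z)^\gamma\Big)^i.$$

The last term tends to $0$, since $P(z)$ decays faster than any power of $|z|$. The first term is at most $b_n\mathbb E(Z_n^{[n]})^\gamma$. $\square$

*Proof of Theorem 3.1.* The set of $\gamma\in[0,1]$ for which $\mathbb EZ_n^\gamma\le1$ for all $n$ is a closed interval $[0,\theta]$. Since $\mathbb EZ_1>1$, we have $\theta<1$. Suppose toward a contradiction that $\theta>0$, and set

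$$\varepsilon=\frac{\theta}{12d+4},\qquad k=8d+1.$$

**Step 1. Marked points are rare.** Apply Lemma 3.2 with $\alpha=\theta+\varepsilon$ and $\gamma$ slightly larger than $\theta$. For large $j$, put

$$U=u^j,\qquad s=js_0,\qquad v=jw,\qquad n=\lfloor U^{2\varepsilon}\rfloor.$$

Then $s$ and $|v|$ are $O(\log n)$. Call $(t,x)$ *marked* if $Z^{[r]}_{t,t+s}(x,x+v)\ge U$, and let $q$ be the probability of this event. By Lemma 3.2 and Markov's inequality,

$$qU^\theta\ge U^{-\varepsilon}\ge(n+1)^{-1/2},\qquad q\le U^{-\theta}\le n^{-6d-2}. \tag{3.1}$$

Let $G$ be the event that no $(t,x)$ with $0\le t\le n-s$ and $|x|\le2n^2$ is marked. It depends only on the first $n$ layers, and $\mathbb P(G^c)=O(n^{-4d-1})$. Lemma 3.3 and the Cauchy–Schwarz inequality give, for large $j$,

$$\mathbb E\big[\mathbf 1_G(Z_n^{[n]})^{\theta/2}\big]\ge\frac1{2b_n}-\mathbb P(G^c)^{1/2}\ge\frac1{4b_n}.$$

Consequently,

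$$\mathbb E\big[\mathbf 1_G(Z_n^{[n]})^{\theta}\big]\ge cn^{-4d}. \tag{3.2}$$

**Step 2. Inserting $k$ marked points.** Fix times $\mathbf t=(t_1<\dots<t_k)$ in $\{1,\dots,n\}$ and sites $\mathbf x=(x_1,\dots,x_k)$ with $|x_i|\le n^2$. Put $t_0=0$, $t_{k+1}=n$, and

$$\tau_i=t_i+(i-1)s,\qquad y_i=x_i+(i-1)v,\qquad I_i=(\tau_i,\tau_i+s].$$

From an environment of length $n+ks$, delete the slabs $I_i$ and shift what remains, to obtain

$$\xi^{\mathbf t}(m,x)=\xi(m+is,x+iv),\qquad t_i<m\le t_{i+1},\quad 0\le i\le k.$$

This is an i.i.d. environment of length $n$, independent of the deleted slabs. Let $E_{\mathbf t,\mathbf x}$ be the event that:

1. $\xi^{\mathbf t}\in G$;
2. each $(\tau_i,y_i)$ is marked;
3. for each $i$, every marked $(\tau_i,y)$ with $|y|\le2n^2$ satisfies $|y-y_i|\le2rs$.

The mark at $(\tau_i,y_i)$ is independent of all marks at time $\tau_i$ and distance greater than $2rs$. By (3.1), conditions 2 and 3 therefore have probability at least $(q/2)^k$.

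On $E_{\mathbf t,\mathbf x}$, the partition function $Z_{n+ks}$ is at least $U^k$ times the contribution to $Z_n^{[n]}$, in the environment $\xi^{\mathbf t}$, of the paths with $\sigma_{t_i}=x_i$ for all $i$. These contributions sum over $\mathbf x$ to $Z_n^{[n]}$. Using subadditivity of $t\mapsto t^\theta$, and then (3.1) and (3.2), we get

$$\sum_{\mathbf t,\mathbf x}\mathbb E\big[Z_{n+ks}^\theta\mathbf 1_{E_{\mathbf t,\mathbf x}}\big]\ge\binom nk\Big(\frac{qU^\theta}2\Big)^kcn^{-4d}\ge cn^{k/2-4d}=cn^{1/2}. \tag{3.3}$$

**Step 3. Few of these events occur together.** Suppose that $E_{\mathbf t,\mathbf x}$ and $E_{\mathbf t',\mathbf x'}$ both occur. Then each slab $I'_h$ meets one of the slabs $I_i$. Otherwise $I_h'$ would survive the deletion defining $\xi^{\mathbf t}$. The marked point $(\tau'_h,y'_h)$ would then give a marked point of $\xi^{\mathbf t}$ whose spatial coordinate has norm at most $n^2+2k|v|\le2n^2$, contrary to condition 1.

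So once one event occurs, at most $(2ks)^k$ values of $\mathbf t'$ are possible. For each of them, condition 3 leaves at most $(4rs+1)^{dk}$ values of $\mathbf x'$. The left side of (3.3) is thus at most

$$(\log n)^C\,\mathbb EZ_{n+ks}^\theta\le(\log n)^C.$$

This is a contradiction for large $j$. $\square$

## 4. Increments of the expected free energy

Superadditivity bounds $a_{n+s}-a_n$ from below. Here we bound it from above, uniformly in $n$.

**Theorem 4.1.** *If $P$ has finite range, then $a_{n+s}-a_n\le Cs^{3/4}$ for all $n\ge0$ and $s\ge1$.*

Let $\Lambda_t$ be the set of sites reachable from $0$ in exactly $t$ steps, and let $\Gamma$ be the group generated by $\Lambda_2$. Passing to the span of $\Lambda_1$, we assume in this section that $\Gamma$ is a lattice of full rank in $\mathbb R^d$. Fix a bounded fundamental domain $Q$ for $\Gamma$. The set $\Lambda_2$ is symmetric and contains $0$, so

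$$w\in\Gamma,\quad t\text{ even},\quad t\ge C|w|\quad\Longrightarrow\quad w\in\Lambda_t. \tag{4.1}$$

### 4.1. A concavity lemma

The next lemma adapts the familiar contraction property of optimal transport along its interpolating segments; compare [2, Chapter 6].

**Lemma 4.2.** *Let $\Delta\supset Q$ be a symmetric convex polytope. Let $\Psi$ be even, concave and piecewise affine on $\Delta$, with $\Psi(0)=0$, and put $\Psi=-\infty$ off $\Delta$. Write $\Psi_\tau(w)=\tau\Psi(w/\tau)$. Let $(U(y))_{y\in\Gamma}$ be a stationary field with all moments finite, and let $z$ be independent of it and uniform on $Q$. Then*

$$\Phi(\tau)=\mathbb E\max_{y\in\Gamma}\{U(y)+\Psi_\tau(z-y)\},\qquad\tau\ge1,$$

*is a concave function of $\tau^{d+1}$.*

*Proof.* On $\Delta$, the function $\Psi$ is the minimum of finitely many affine functions $c_\alpha+h_\alpha\cdot w$, with $c_\alpha\ge0$. Write $\Delta=\{w:e\cdot w\le1\text{ for }e\in E\}$ with $E$ finite, and add the functions $\kappa(1-e\cdot w)$ to this family. Since $\Psi\le0$, the new minimum agrees with $\Psi$ on $\Delta$. Off $\Delta$, it decreases to $-\infty$ as $\kappa\to\infty$.

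For each $\kappa>0$ the new minimum decreases at least linearly at infinity, so the maximum over $y$ is attained and integrable. By monotone convergence, it suffices to treat a fixed $\kappa$. We may thus assume that on all of $\mathbb R^d$,

$$\Psi_\tau(w)=\min_\alpha\{\tau c_\alpha+h_\alpha\cdot w\}.$$

For almost every $v$, exactly one of the affine functions attains $\Psi(v)$. Let $H(v)\ge0$ be its constant term. For $z\in\mathbb R^d$, let $y(\tau,z)$ be the lexicographically first maximizer of $U(y)+\Psi_\tau(z-y)$.

The maximum is uniformly Lipschitz in $\tau$. For almost every $(\tau,z)$, its derivative equals that of the maximizing term, namely $H((z-y(\tau,z))/\tau)$. By stationarity, for almost every $\tau$,

$$\begin{aligned}\Phi'(\tau)&=\frac1{\operatorname{vol}Q}\sum_{y\in\Gamma}\int_Q\mathbb P\big(y(\tau,z-y)=0\big)\,H\Big(\frac{z-y}\tau\Big)\,dz\\&=\frac{\tau^d}{\operatorname{vol}Q}\int_{\mathbb R^d}\mathbb P\big(y(\tau,\tau v)=0\big)\,H(v)\,dv.\end{aligned}$$

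For $\tau'<\tau$, concavity gives

$$\Psi_{\tau'}(\tau'v-y)-\Psi_{\tau'}(\tau'v)\le\Psi_\tau(\tau v-y)-\Psi_\tau(\tau v).$$

Hence $y(\tau,\tau v)=0$ implies $y(\tau',\tau'v)=0$. So $\Phi'(\tau)/\tau^d$ agrees almost everywhere with a non-increasing function, which proves the claim. $\square$

### 4.2. Coarse-graining

The following approximation is in the spirit of Alexander [1]. Its lower bound uses the Shapley–Folkman rounding argument.

**Lemma 4.3.** *We have $a_n\ge-Cn^{3/4}$. Moreover, for all large even $\ell$, all $n\ge0$, and all integers $j\ge2$ and $1\le i\le j$,*

$$a_{n+(2j+i)\ell}-a_{n+2j\ell}\le C_1\frac ij\,(a_{n+2j\ell}-a_{n+j\ell})^++C\big(\ell+j\sqrt{\ell\log\ell}\big), \tag{4.2}$$

*where $C_1=(d+1)3^d$.*

*Proof.* For $w\in\Lambda_t$, put $g_t(w)=\mathbb E\log Z_t(w)$. Then $-Ct\le g_t(w)\le a_t\le0$ and $g_{t+t'}(w+w')\ge g_t(w)+g_{t'}(w')$.

Let $G$ be the least concave majorant of $g_\ell$ on the convex hull $\Delta$ of $\Lambda_\ell$. It is even and piecewise affine, and

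$$-C\ell\le G\le G(0)\le a_\ell.$$

For large $\ell$, we have $Q\subset\Delta$. We apply Lemma 4.2 with $\Psi=G-G(0)$ and $U(y)=\log\sum_xZ_{0,n}(y,x)$. Also define

$$\Phi_0(j)=\mathbb E\max_{y\in\Gamma}\{U(y)+\Psi_j(y)\}.$$

**Upper bound.** Decompose a path of length $j\ell+n$ according to its positions $y_m$ at times $m\ell$, for $0\le m\le j$. Set

$$W=\sum_{y_1,\dots,y_j}\prod_{m=1}^je^{-g_\ell(y_m-y_{m-1})}Z_{(m-1)\ell,m\ell}(y_{m-1},y_m),$$

where the sum is over sequences with increments in $\Lambda_\ell$. By concavity of $G$,

$$\log Z_{j\ell+n}\le\log W+\max_y\{U(y)+jG(y/j)\},$$

with $U$ computed from the last $n$ layers. Lemma 2.1 gives $\mathbb EW^\gamma\le(\#\Lambda_\ell\cdot e^{C\gamma^2\ell})^j$. Taking $\gamma=\sqrt{(\log\ell)/\ell}$, we obtain

$$a_{n+j\ell}\le\Phi_0(j)+jG(0)+Cj\sqrt{\ell\log\ell}. \tag{4.3}$$

When $n=0$, we have $\Phi_0=0$. Dividing by $j$ and letting $j\to\infty$ shows that

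$$a_\ell\ge G(0)\ge-C\sqrt{\ell\log\ell}. \tag{4.4}$$

Together with (2.2), this proves the first assertion.

**Lower bound.** Let $y\in\Gamma\cap j\Delta$. By Carathéodory's theorem, $(y/j,G(y/j))$ is a convex combination of $d+2$ points $(w_m,g_\ell(w_m))$, with weights $\pi_m$. Use $\lfloor j\pi_m\rfloor$ blocks of length $\ell$ and displacement $w_m$, for each $m$. The remaining displacement belongs to $\Gamma$ and has norm at most $C\ell$. By (4.1) and $g_\ell\le0$, there is a constant integer $c_0$ such that

$$g_{(j+c_0)\ell}(y)\ge jG(y/j)-C\ell.$$

Now compute $U$ from the $n$ layers following time $(j+c_0)\ell$, and let $y$ maximize $U(y)+\Psi_j(y)$. This $y$ is independent of the earlier layers. Hence, by (2.2),

$$a_{n+j\ell}\ge\Phi_0(j)+jG(0)-C\ell. \tag{4.5}$$

**Conclusion.** Concavity gives $\Psi_{\tau+\tau'}(w+w')\ge\Psi_\tau(w)+\Psi_{\tau'}(w')$, and $\Psi(\pm z)\ge-C\ell$ for $z\in Q$. Thus

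$$\Phi_0(j-1)-C\ell\le\Phi(j)\le\Phi_0(j+1)+C\ell.$$

Combining this with (2.2) and (4.3)–(4.5), we find

$$|\Phi(j)-a_{n+j\ell}|\le C\big(\ell+j\sqrt{\ell\log\ell}\big),\qquad j\ge2.$$

By Lemma 4.2,

$$\Phi(2j+i)-\Phi(2j)\le\frac{(2j+i)^{d+1}-(2j)^{d+1}}{(2j)^{d+1}-j^{d+1}}\,\big(\Phi(2j)-\Phi(j)\big).$$

The fraction is at most $C_1i/j$, and (4.2) follows. $\square$

*Proof of Theorem 4.1.* Define

$$A_N=\sup_{n\le N,\ s\ge1}s^{-3/4}(a_{n+s}-a_n)^+.$$

This is finite because $a_{n+s}\le0$. Fix an integer $K\ge2$ with $C_1K^{-1}(2K)^{3/4}\le1/2$. For large $s$, set

$$\ell=2\lceil s^{3/4}\rceil,\qquad i=\lceil s/\ell\rceil,\qquad j=Ki.$$

Then $j\ell\le2Ks$ and $\ell+j\sqrt{\ell\log\ell}\le Cs^{3/4}$.

If $n<2j\ell$, then $a_{n+s}-a_n\le-a_n\le Cs^{3/4}$. If $2j\ell\le n\le N$, apply (4.2) with $n-2j\ell$ in place of $n$. Together with (2.2), this gives

$$a_{n+s}-a_n\le C_1K^{-1}A_N(2Ks)^{3/4}+Cs^{3/4}\le(A_N/2+C)\,s^{3/4}.$$

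Bounded values of $s$ are covered by (2.2). Therefore $A_N\le A_N/2+C$, with $C$ independent of $N$. $\square$

## 5. Decay of the ordered atoms

For a probability mass function $\pi$ on $V$, let

$$\operatorname{tail}_N(\pi)=\min_{\#A\le N}\pi(A^c)$$

be the mass outside its $N$ heaviest atoms.

**Definition 5.1.** A family of systems is *tame* if, for every $K\ge1$,

$$\lim_{N\to\infty}\ \sup_{(f,n)}\ \max_{0\le t\le n}\mathbb P\big(\operatorname{tail}_N(\mu_n^f(\sigma_t=\cdot))\ge N^{-K}\big)=0.$$

For a tame family, it follows that

$$e_N:=\sup_{(f,n)}\max_{0\le t\le n}\mathbb E\operatorname{tail}_N(\mu_n^f(\sigma_t=\cdot))\longrightarrow0. \tag{5.1}$$

**Proposition 5.2.** *Assume* (F). *A family of systems is tame if, for a common constant $C$, each member satisfies*

$$\mathbb E\log Z^f_{n+s}-\mathbb E\log Z_n^f\le Cs^{3/4}\quad\text{for all }s\ge1.$$

The proof rests on the following estimate.

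**Lemma 5.3.** *Assume* (F), *and fix $K\ge1$. There are integers $s_N=O(\log N)$ and numbers $\varepsilon_N\to0$ such that, for large $N$, every probability mass function $\pi$ on $V$ satisfies*

$$\mathbb E\log\sum_x\pi(x)Z_{0,s_N}(x,x)\ge\Big(\tfrac12\mathbf 1\{\operatorname{tail}_N(\pi)\ge N^{-K}\}-\varepsilon_N\Big)\log N.$$

*Proof.* Apply Lemma 3.2 with $\alpha=1/(2K+5)$, $w=0$ and $s_0$ even. Let $j$ be minimal with $u^j\ge N^{K+2}$, and put $s=s_N=js_0$. Call $x$ *good* if $Z^{[r]}_{0,s}(x,x)\ge N^{K+2}$. For large $N$, this event has probability $q\ge N^{-1/2}$.

Let $Y=\sum_x\pi(x)Z_{0,s}(x,x)$. By convexity of $t\mapsto(\log t)^-$ and Lemma 2.2,

$$\mathbb E(\log Y)^-\le\mathbb E(\log Z_s(0))^-=o(\log N),$$

uniformly in $\pi$. It remains to show that $\mathbb P(Y\ge N)\ge1/2$ whenever $\operatorname{tail}_N(\pi)\ge N^{-K}$.

Set $\rho(x)=\min\{\pi(x),N^{-K-1}\}$. Then $\|\rho\|\ge N^{-K}$. This is clear if at least $N$ atoms of $\pi$ exceed $N^{-K-1}$, and otherwise $\|\rho\|\ge\operatorname{tail}_N(\pi)$.

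Let $S=\sum_x\rho(x)\mathbf 1\{x\text{ is good}\}$. Sites in different copies, or at distance greater than $2rs$, are good independently. Hence

$$\frac{\operatorname{Var}S}{(\mathbb ES)^2}\le\frac{(4rs+1)^dN^{-K-1}}{q\|\rho\|}\le\frac{(4rs+1)^d}{N^{1/2}}\longrightarrow0.$$

So for large $N$, with probability at least $1/2$, we have $Y\ge N^{K+2}S\ge N^{K+2}q\|\rho\|/2\ge N$. $\square$

*Proof of Proposition 5.2.* Fix $K$, a system $(f,n)$, and $t\le n$. Put $s=s_N$. From an environment of length $n+s$, delete the layers in $(t,t+s]$. Let $\widetilde Z_n^f$ and $\pi$ be the partition function and the time-$t$ marginal in the remaining environment. Keeping only paths with $\sigma_t=\sigma_{t+s}$ gives

$$Z^f_{n+s}\ge\widetilde Z_n^f\sum_x\pi(x)Z_{t,t+s}(x,x).$$

The deleted layers are independent of $\pi$. Taking logarithms and applying Lemma 5.3, we obtain

$$Cs_N^{3/4}\ge\Big(\tfrac12\mathbb P\big(\operatorname{tail}_N(\pi)\ge N^{-K}\big)-\varepsilon_N\Big)\log N.$$

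Divide by $\log N$ and let $N\to\infty$. $\square$

## 6. Mixing along the path

Fix a tame family. For a system $(f,n)$ in the family, write $\mu=\mu_n^f$, and define $D(s,t)$ from $\mu$ as in Section 1.3. All choices of constants in this section are uniform over the family.

**Proposition 6.1.** *As $t-s\to\infty$, $\mathbb ED(s,t)\to0$, uniformly over the family and over $0\le s\le t\le n$.*

### 6.1. Conditional independence

For a probability measure $\pi$ on tuples $(x,y_1,\dots,y_k)$, define

$$\pi^\otimes(x,y_1,\dots,y_k)=\pi(x)\prod_{j=1}^k\pi(y_j\mid x).$$

The next lemma is a relative of the pinning lemma [19]. Because of the Markov property, one pin is enough.

**Lemma 6.2.** *For all $k\ge1$ and $\delta>0$ there is $m$ with the following property. Every interval of length $m$ in $[0,n]$ contains deterministic times $t_0<\dots<t_k$ such that the law $\pi$ of $(\sigma_{t_0},\dots,\sigma_{t_k})$ under $\mu$ satisfies $\mathbb E\|\pi-\pi^\otimes\|\le\delta$.*

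*Proof.* For $s<t$, let $Q_{s,t}=\mu(\sigma_t=\cdot\mid\sigma_s)$ and

$$I(s,t)=\mathbb E\,\mu\big(\|Q_{s,t}\|_2^2\big)\in[0,1].$$

For $a<s<t$, the Markov property gives $\mu(Q_{s,t}\mid\sigma_a)=Q_{a,t}$. Therefore

$$\mathbb E\,\mu\big(\|Q_{s,t}-Q_{a,t}\|_2^2\big)=I(s,t)-I(a,t).$$

Color each pair $s<t$ by $\lfloor I(s,t)/\eta\rfloor$. By Ramsey's theorem, for $m=m(k,\eta)$ the interval contains $t_0<\dots<t_k$ with all pairs of the same color. Apply the Cauchy–Schwarz inequality on the $N$ heaviest atoms of $\sigma_{t_j}$, and (5.1) on their complement:

$$\mathbb E\,\mu\big(\|Q_{t_{j-1},t_j}-Q_{t_0,t_j}\|\big)\le\sqrt{N\eta}+2e_N.$$

We pass from $\pi$ to $\pi^\otimes$ by replacing the kernel $Q_{t_{j-1},t_j}$ with $Q_{t_0,t_j}$, for $j=k,k-1,\dots,1$ in turn. This gives $\mathbb E\|\pi-\pi^\otimes\|\le k(\sqrt{N\eta}+2e_N)$. Choose $N$ large and then $\eta$ small. $\square$

### 6.2. A layer of small influence

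**Lemma 6.3.** *For every $\eta>0$ there is $m$ with the following property. Every interval of length $m$ in $[0,n]$ contains deterministic times $a<t$ such that*

$$\mathbb E\|\mu(\sigma_a=\cdot)-\mu'(\sigma_a=\cdot)\|\le\eta,$$

*where $\mu'$ is obtained from $\mu$ by independently resampling the layer at time $t$.*

*Proof.* Fix $\gamma\in(0,1/2]$. We will choose $k$, $R$ and $\delta$, in that order, and take $t_0<\dots<t_k$ from Lemma 6.2. Put $N=\lfloor e^{\gamma^2k}\rfloor$.

Let $\nu$ be the law of $(x,y_1,\dots,y_k)=(\sigma_{t_0},\dots,\sigma_{t_k})$ under the polymer measure in which layers $t_1,\dots,t_k$ are replaced by the constant $1$. For a $k$-tuple of layers $\zeta$ and a nonzero finite measure $\alpha$, write

$$F_\zeta=\prod_{j=1}^k\zeta_j(y_j),\qquad\alpha^\zeta=\frac{F_\zeta\,\alpha}{\alpha(F_\zeta)}.$$

Let $\xi=(\xi_1,\dots,\xi_k)$ denote the actual layers at these times, so that $\nu^\xi$ is the law of the tuple under $\mu$. Let $\xi'$ and $\zeta$ be two further independent copies of $\xi$.

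**Step 1. Approximating $\nu$ without looking at $\xi$.** Let $A$ consist of the $N$ heaviest atoms of the $x$-marginal of $\nu^\zeta$, or all its atoms if there are fewer. We can arrange that, with probability at least $1-\gamma$, all of the following hold:

1. $\nu(F_\zeta^{\pm1})\le M^{2k}$;
2. $\nu^\zeta(x\notin A)\le M^{-10k}$;
3. $\nu(\min_j\zeta_j(y_j)<1/R)\le M^{-3k}$;
4. $\|\nu^\zeta-(\nu^\zeta)^\otimes\|\le M^{-5k}R^{-k}$.

Indeed, for 1 and 2, take $k$ large and use Lemma 2.1(a) and tameness with $K=20\gamma^{-2}\log M$. We also require $2M^{-k/2}\le\gamma$. The left side of 3 has expectation at most $kM/R$, so we next take $R$ large. For 4, take $\delta$ small.

Define

$$\widehat\nu=\nu(F_\zeta)\,\mathbf 1\{x\in A\}\prod_{j=1}^k\min\{1/\zeta_j(y_j),R\}\cdot(\nu^\zeta)^\otimes.$$

Since $\nu=\nu(F_\zeta)F_\zeta^{-1}\nu^\zeta$, we have

$$\|\nu-\widehat\nu\|\le\nu(x\notin A)+\nu\big(\min_j\zeta_j(y_j)<1/R\big)+\nu(F_\zeta)R^k\|\nu^\zeta-(\nu^\zeta)^\otimes\|.$$

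By the Cauchy–Schwarz inequality,

$$\nu(x\notin A)^2\le\nu^\zeta(x\notin A)\,\nu(F_\zeta)\,\nu(1/F_\zeta).$$

Thus 1–4 imply $\|\nu-\widehat\nu\|\le3M^{-3k}$.

Next, observe that

$$\tfrac12\|\nu^\xi-\widehat\nu^\xi\|\le\min\big\{1,\ |\nu-\widehat\nu|(F_\xi)\,\nu(1/F_\xi)\big\}.$$

The layers $\xi$ are independent of $(\nu,\widehat\nu)$. By (2.3) and Lemma 2.1(a), the conditional expectation of the left side is at most $M^k\|\nu-\widehat\nu\|^{1/2}$. When 1–4 hold, this is at most $\gamma$. Consequently,

$$\mathbb E\|\nu^\xi-\widehat\nu^\xi\|\le4\gamma. \tag{6.1}$$

The same bound holds if one $\xi_j$ is replaced by $\xi_j'$.

**Step 2. An entropy bound.** Condition on $\widehat\nu$. This measure has the form $b(x)\prod_jc_{j,x}(y_j)$, where $b$ is supported on $A$ and each $c_{j,x}$ is a probability vector. The $x$-marginal of $\widehat\nu^\xi$ is therefore

$$q(x)\propto b(x)\prod_{j=1}^kX_j(x),\qquad X_j(x)=\sum_yc_{j,x}(y)\xi_j(y).$$

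Let $q_j$ be defined in the same way with $\xi_j'$ in place of $\xi_j$. The normalizing constants of $q$ and $q_j$ have the same law, so their expected logarithms cancel in the relative entropy. Since $\xi'_j$ is independent of $q$, we get

$$\sum_{j=1}^k\mathbb E\operatorname{KL}(q\,\|\,q_j)=\mathbb E\sum_{x\in A}q(x)S(x),\qquad S(x)=\sum_{j=1}^k\big(\log X_j(x)-\mathbb E\log X_j(x)\big).$$

Each $S(x)$ has the form considered in Lemma 2.1. By (2.1), the right side is at most

$$\mathbb E\max_{x\in A}S(x)\le\gamma^{-1}\log N+C\gamma k\le C\gamma k.$$

Now remove the conditioning. Some deterministic $j$ satisfies $\mathbb E\operatorname{KL}(q\,\|\,q_j)\le C\gamma$, and Pinsker's inequality gives $\mathbb E\|q-q_j\|\le C\sqrt\gamma$. By (6.1), the times $a=t_0$ and $t=t_j$ satisfy the claim with bound $8\gamma+C\sqrt\gamma$. Here $C$ depends only on $M$, so we may choose $\gamma$ small. $\square$

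### 6.3. Proof of Proposition 6.1

By the Markov property, $D(s',t')\le D(a,t)$ whenever $s'\le a<t\le t'$. It therefore suffices to show that the times given by Lemma 6.3 have $\mathbb ED(a,t)$ small when $\eta$ is small.

Write $\xi(y)=\xi(t,y)$, and let $c$ be the time-$t$ marginal when this layer is replaced by $1$. Define

$$X=\sum_yc(y)\xi(y),\qquad\pi(y)=\frac{c(y)\xi(y)}X,\qquad K_y=\mu(\sigma_a=\cdot\mid\sigma_t=y).$$

Then $\pi$ is the time-$t$ marginal of $\mu$, and $K_y$ does not depend on layer $t$. The time-$a$ marginal is $\bar K=\sum_y\pi(y)K_y$, and

$$D(a,t)=\sum_y\pi(y)h_y,\qquad h_y=\|K_y-\bar K\|\le2.$$

Fix $b,R>0$, and let $B=\{y:c(y)\ge b\}$. This set has at most $1/b$ elements and does not depend on layer $t$. If $A$ consists of the $N$ heaviest atoms of $\pi$, then

$$\pi(A\setminus B)\le X^{-1}\Big(NbR+\sum_yc(y)\xi(y)\mathbf 1\{\xi(y)>R\}\Big).$$

Hence (2.3) and (5.1) give

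$$\mathbb E\pi(B^c)\le e_N+M^{1/2}\big(NbR+\mathbb E[\xi;\xi>R]\big)^{1/2}. \tag{6.2}$$

For $y\in B$, let $\bar K^y$ be the time-$a$ marginal after $\xi(y)$ alone is replaced by an independent copy $\xi'(y)$. Direct calculation gives

$$\bar K^y-\bar K=\frac{c(y)(\xi'(y)-\xi(y))}{X+c(y)(\xi'(y)-\xi(y))}\,(K_y-\bar K).$$

Since $\xi$ is not constant, there is $r>0$ such that $\mathbb P(|\xi-v|\ge r)\ge r$ for every real $v$. On the event $\{X\le R\}$, the average of $\|\bar K^y-\bar K\|$ over $\xi'(y)$ is therefore at least $h_y\,br^2/(R+br)$.

On the other hand, let $\bar K'$ be the time-$a$ marginal after a further independent resampling of the whole layer. Given $f$ and the other layers, $(\bar K,\bar K')$ and $(\bar K^y,\bar K')$ have the same law. By the triangle inequality and Lemma 6.3,

$$\mathbb E\sum_{y\in B}\|\bar K^y-\bar K\|\le\frac2b\,\mathbb E\|\bar K-\bar K'\|\le\frac{2\eta}b.$$

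Combining these estimates with $\mathbb P(X>R)\le M/R$, we arrive at

$$\mathbb ED(a,t)\le\frac{2M}R+2\,\mathbb E\pi(B^c)+\frac{2\eta(R+br)}{b^2r^2}.$$

In view of (6.2), the right side can be made arbitrarily small by choosing $N$ and $R$ large, then $b$ small, and finally $\eta$ small. $\square$

## 7. Proofs of main results

We first record a consequence of the definition of $D$. Let $q_i$ be the $\mu_n^f$-probability that the path lies in the $i$th copy of $\mathbb Z^d$. Since $\sigma_0$ and $\sigma_n$ always lie in the same copy,

$$D(0,n)\ge1-\sum_iq_i^2\ge1-\max_iq_i. \tag{7.1}$$

### 7.1. Walks of finite range

By Theorems 3.1 and 4.1 and Proposition 5.2, the family $\{(\delta_0,n):n\ge0\}$ is tame.

*Proof of Theorem 1.2.* Part (a) is Proposition 6.1.

For (b), the covariance of $\mathbf 1\{\sigma_s=\sigma_s'\}$ and $\mathbf 1\{\sigma_t=\sigma_t'\}$ under $\mu_n^{\otimes2}$ is at most $2D(s,t)$. So (a) implies that the expected variance of $\mathcal R$ tends to $0$.

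Let $\bar T$ be the average of $\operatorname{tail}_N(\mu_n(\sigma_t=\cdot))$ over $1\le t\le n$. The Cauchy–Schwarz inequality gives $\mu_n^{\otimes2}(\mathcal R)\ge(1-\bar T)^2/N$. Thus $\mu_n^{\otimes2}(\mathcal R)\ge1/(4N)$ with probability at least $1-2e_N$. By Chebyshev's inequality,

$$\limsup_{n\to\infty}\mathbb E\,\mu_n^{\otimes2}\big(\mathcal R\le1/(8N)\big)\le2e_N.$$

Now let $N\to\infty$. $\square$

*Proof of Theorem 1.1.* Let $L$ bound the length of a step, and fix $m$. If $t<m$, then $|\sigma_t-x_{n,t}|\le2Lm$ surely. Suppose $t\ge m$, and write $D=D(t-m,t)$. Since $|\sigma_t-\sigma_{t-m}|\le Lm$, two independent samples satisfy

$$\mu_n^{\otimes2}\big(|\sigma'_t-\sigma_{t-m}|>Lm\big)\le D.$$

Hence some ball of radius $Lm$ has mass at least $1-D$ under $\mu_n(\sigma_t=\cdot)$.

With probability at least $1-2e_N$, the mode has mass at least $1/(2N)$. If also $D<1/(2N)$, then the mode belongs to this ball. Therefore

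$$\mathbb E\,\mu_n\big(|\sigma_t-x_{n,t}|>2Lm\big)\le2e_N+(2N+1)\,\mathbb ED.$$

Choose $N$ large, and then use Theorem 1.2(a) to choose $m$. $\square$

*Proof of Theorem 1.3.* Let $f$ give mass $1/2$ to the origin of each of two copies of $\mathbb Z^d$. Then $\mu_n^f$ is a mixture of two independent polymer measures, with weights proportional to their partition functions $Z_n$ and $Z_n'$.

The value of $\operatorname{tail}_{2N}$ on a mixture of two measures is at most the larger of their values of $\operatorname{tail}_N$. So the family $\{(f,n):n\ge0\}$ is tame. By Proposition 6.1 and (7.1),

$$\frac{\max\{Z_n,Z_n'\}}{Z_n+Z_n'}\longrightarrow1\quad\text{in probability}.$$

That is, $|\log Z_n-\log Z_n'|\to\infty$ in probability. To finish, note that for every $a$,

$$\mathbb P(|\log Z_n-a|\le L)^2\le\mathbb P(|\log Z_n-\log Z_n'|\le2L).\qquad\square$$

### 7.2. The single-copy condition

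We use the following facts from [3, Sections 2.4 and 2.6–2.10], which hold under the moment assumption of Theorem 1.4.

- Subprobability mass functions on $V$, taken modulo translations within copies and relabeling of the occupied copies, form a compact metric space $\mathcal S$. The quotient map is Borel for the $\ell^1$ topology.
- There are a Feller kernel $T$ and a continuous function $R$ on $\mathcal S$. When $f$ has total mass one, $Tf$ is the law of the endpoint distribution of $\mu_1^f$, and $R(f)=\mathbb E\log Z_1^f$.
- The minimum of $\int R\,d\rho$ over $T$-invariant probability measures $\rho$ equals $p(\beta)$, which is $0$ in our normalization. Let $\mathcal M$ be the set of minimizers. Under (1.3), every $\rho\in\mathcal M$ is concentrated on functions of total mass one.
- The largest mass $m(f)$ that $f$ gives to one copy of $\mathbb Z^d$ is a lower semicontinuous function on $\mathcal S$.

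The *single-copy condition* says that every $\rho\in\mathcal M$ is concentrated on functions supported in one copy. Under (1.3), this is equivalent to $\int m\,d\rho=1$ for all $\rho\in\mathcal M$.

For an initial law $f$ on $V$, let $f_n$ be the endpoint distribution of $\mu_n^f$. In $\mathcal S$, the sequence $(f_n)$ is a Markov chain with kernel $T$, and

$$\mathbb E\log Z_n^f=\sum_{i<n}\mathbb ER(f_i). \tag{7.2}$$

*Proof of Theorem 1.4(a).* Let $\rho\in\mathcal M$. By the Jankov–von Neumann selection theorem [14, Theorem 18.1], there is a random probability mass function $f$ on $V$ whose class has law $\rho$. Take it to be independent of the environment. Each $f_n$ then has law $\rho$, and (7.2) gives $\mathbb E\log Z_n^f=0$ for all $n$.

By Theorem 3.1 and Proposition 5.2, the family $\{(f,n):n\ge0\}$ is tame. Proposition 6.1 and (7.1) now give

$$1-\int m\,d\rho=1-\mathbb E\,m(f_n)\le\mathbb ED(0,n)\longrightarrow0.$$

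This is the single-copy condition. The assertion about Theorem A follows from [3, Theorem 2.10.7(b)]. $\square$

*Proof of Theorem 1.4(b).* We first show that (F) fails. Since $\sum_xP(x)^\alpha=\infty$, there is $K\ge1$ with $\operatorname{tail}_N(P)\ge N^{-K}$ for infinitely many $N$. Suppose (F) held. Apply Jensen's inequality to the first layer, and then Lemma 5.3 with $\pi=P$. Along these $N$, we would obtain

$$a_{s_N+1}\ge\mathbb E\log\xi+\mathbb E\log\sum_xP(x)Z_{1,s_N+1}(x,x)\longrightarrow\infty.$$

This contradicts $a_n\le0$. So there is $\theta\in(0,1)$ such that

$$c_n:=(\mathbb EZ_n^\theta)^{1/\theta}\le1\quad\text{for every }n.$$

We now use the standard invariance of Poisson–Dirichlet weights under independent multiplication; see [20]. Let $w_1>w_2>\cdots$ be the points of a Poisson process on $(0,\infty)$ with intensity $\theta w^{-\theta-1}\,dw$, independent of the environment. Their sum $W$ is a positive stable variable, so $\mathbb E|\log W|<\infty$. Let $f$ give mass $w_i/W$ to the origin of the $i$th copy.

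The partition functions $Z_n^{(i)}$ of the different copies are i.i.d. Hence the point process $\{w_iZ_n^{(i)}\}$ has the same law as $\{c_nw_i\}$. It follows that

$$\mathbb E\log Z_n^f=\log c_n\le0,\qquad\mathbb E\,m(f_n)=\mathbb E(w_1/W)<1.$$

Let $\rho$ be a subsequential limit of the Cesàro averages of the laws of $f_n$. It is invariant because $T$ is Feller. By (7.2) and continuity of $R$, it satisfies $\int R\,d\rho\le0$, so $\rho\in\mathcal M$. Lower semicontinuity gives

$$\int m\,d\rho\le\mathbb E(w_1/W)<1.$$

Thus the single-copy condition fails. $\square$

## 8. Open problems

The results above leave several questions unanswered.

1. Theorem 1.1 gives tightness of the recentered endpoint distribution, but not convergence in law. Does it converge, and is $\mathcal M$ a single point when $P$ has finite range?
2. The proofs give no explicit rates in Theorems 1.1–1.3. In particular, they do not show that the fluctuation exponent is positive.
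3. Symmetry of $P$ lets us insert favorable blocks with no net displacement. Can it be removed?
4. The proof of Theorem 4.1 uses the free endpoint. Its analogue for $\mathbb E\log Z_{2n}(0)$ would be the main ingredient needed to treat point-to-point polymers at every length.
5. Theorem 1.4(b) concerns the set $\mathcal M$. For a walk with power-law tails, does the polymer started from a single site also fail to have one favorite region?
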